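\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\mX}{\mathcal X}
\newcommand{\mN}{\mathcal N}
\newcommand{\mS}{\mathcal S}
\newcommand{\mF}{\mathcal F}
\newcommand{\mI}{\mathcal I}
\newcommand{\mU}{\mathcal U}
\newcommand{\X}{\mathbf X}
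\newcommand{\Y}{\mathbf Y}
\newcommand{\M}{\mathbf M}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator*{\UC}{UC-lim}
\newcommand{\epdd}{\mathrm{epdd}}
\newcommand{\pdd}{\mathrm{pdd}}
\newcommand{\epddB}{\mathrm{epdd}^{\mathrm B}}
\newcommand{\pddB}{\mathrm{pdd}^{\mathrm B}}

\title[A correspondence principle for popular differences]{A correspondence principle for Khintchine-type recurrence and popular differences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Khintchine-type recurrence theorems for ergodic systems are equivalent to popular difference theorems for finite sets. Let $P\subseteq\Z^d$ be finite and let $\kappa>0$. We prove that the set
$$\Big\{n\in\Z:\mu\Big(\bigcap_{v\in P}T_{nv}^{-1}A\Big)>\mu(A)^\kappa-\eps\Big\}$$
is syndetic for all ergodic $\Z^d$-systems, all $A$ and all $\eps>0$ if and only if every subset of $\{1,\dots,N\}^d$ of density $\alpha$ contains $(\alpha^\kappa-o(1))N^d$ translates of $nP$ for some $n\neq0$ (Theorem \ref{main}). In particular, the theorem of Bergelson, Host, and Kra and the theorems of Green and of Green and Tao imply one another.

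For an arbitrary matrix pattern, the ergodic and finitary popular difference densities, the latter asking for a positive proportion of differences, agree up to a constant rescaling of $\alpha$. They agree exactly once differences are localized to Bohr sets (Theorem \ref{matrix}). We also give versions for finite abelian groups. As applications, we prove conjectures of Ackelsberg, Bergelson, and Shalom and of Ackelsberg on 3-point configurations in finite sets. The principle fails for multiplicative boxes in $\N$, which answers a question about geometric progressions.

The proofs use no description of characteristic factors. They rely on random sampling of a lattice, a suspension, and a regularity statement obtained from the theory of exchangeable arrays (Proposition \ref{regularity}).
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a countable abelian group $G$, a \emph{$G$-system} $\X=(X,\mX,\mu,(T_g)_{g\in G})$ is a measure-preserving action of $G$ on a standard probability space. We write $T_gf=f\circ T_g$. The system is \emph{ergodic} if all invariant sets have measure $0$ or $1$, and a $\Z^d$-system is \emph{totally ergodic} if $Q\Z^d$ acts ergodically for every $Q\in\N$. A subset of $G$ is \emph{syndetic} if finitely many of its translates cover $G$. We put $[N]=\{1,\dots,N\}$ and use $\E_{x\in S}$ for the average over a finite set $S$.

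\subsection{Khintchine-type recurrence and popular differences}

The study of large intersections in multiple recurrence began with the following theorem.

\begin{thm}[\cite{BHK}, Theorem 1.2]\label{bhk}
Let $k\le3$. For every ergodic $\Z$-system, every $A\in\mX$, and every $\eps>0$, the set
$$\left\{n\in\Z:\mu\left(A\cap T^{-n}A\cap\dots\cap T^{-kn}A\right)>\mu(A)^{k+1}-\eps\right\}$$
is syndetic.
\end{thm}

Bergelson, Host, and Kra left the analogous statement for finite sets as an open problem. It was solved by Green for $k=2$, with an arithmetic regularity lemma, and by Green and Tao for $k=3$, with quadratic Fourier analysis.

\begin{thm}[\cite{Green}, Theorem 1.10; \cite{GT}, Theorem 1.12]\label{gt}
Let $k\le3$ and $\alpha,\eps>0$. If $N$ is large and $E\subseteq[N]$ has $|E|\ge\alpha N$, then for some $n\ne0$,
$$\left|E\cap(E-n)\cap\dots\cap(E-kn)\right|>(\alpha^{k+1}-\eps)N.$$
\end{thm}

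Since then the two subjects have grown side by side, and many results have been proved twice. For corners, the critical exponent is $4$ in ergodic systems by \cite{Chu,DS}, and in finite sets by \cite{Man,FSSSZ,Berger}. For 3-point matrix patterns of full rank, the ergodic theorem is in \cite{ABB} and the finitary one in \cite{BSST} (see also \cite{Kovac}). Other results, such as the recurrence theorems for singular patterns in \cite{ABS,Ack}, have finitary analogues that were only conjectured. The lack of a passage between the two settings is pointed out in \cite{BSST,ABS,Ack}.

The obstacle is ergodicity. Furstenberg's correspondence principle turns a sequence of finite sets into a system that is usually not ergodic, and Theorem \ref{bhk} is false for such systems \cite[Theorem 2.1]{BHK}. Decomposing the system does not help, because the good values of $n$ vary from one ergodic component to another.

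We now set up the problem for general linear configurations.

\begin{defn}
A \emph{pattern} is a tuple $\M=(M_0,\dots,M_k)$ of $d\times r$ integer matrices with $M_0=0$ and $\bigcap_i\ker M_i=\{0\}$.\footnote{A common kernel can be removed by changing the basis of $\Z^r$ and deleting the idle coordinates.} For a set $A$ in a $\Z^d$-system, a set $E\subseteq[N]^d$, and $n\in\Z^r$, put
$$I_A(n)=\mu\Big(\bigcap_{i=0}^kT_{M_in}^{-1}A\Big),\qquad I_E(n)=\frac1{N^d}\Big|\bigcap_{i=0}^k(E-M_in)\Big|.$$
A finite set $P\subseteq\Z^d$ containing $0$ is regarded as a pattern with $r=1$.
\end{defn}

For $\alpha\in(0,1)$, the \emph{ergodic popular difference density} $\epdd_\M(\alpha)$ of Ackelsberg, Bergelson, and Shalom \cite{ABS} is the supremum of all $\beta$ such that $\{n:I_A(n)>\beta\}$ is syndetic whenever the system is ergodic and $\mu(A)\ge\alpha$.\footnote{In \cite{ABS} one takes $\mu(A)=\alpha$. The result is the same, since one may multiply by a Bernoulli shift and shrink $A$.} For $r=1$, the \emph{popular difference density} $\pdd_P(\alpha)$ of Sah, Sawhney, and Zhao \cite{SSZ} is the supremum of all $\beta$ such that, for large $N$, every $E\subseteq[N]^d$ with $|E|\ge\alpha N^d$ has $I_E(n)>\beta$ for some $n\ne0$.

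\begin{quest}[\cite{ABB}, Question 1.16; \cite{ABS}, Subsection 1.4]\label{question}
Does a Khintchine-type theorem for ergodic systems imply its finitary counterpart? Do the ergodic and finitary popular difference densities coincide?
\end{quest}

\subsection{Main results}

Our first theorem says that a power bound holds in one setting exactly when it holds in the other.

\begin{thm}\label{main}
Let $P\subseteq\Z^d$ be a finite set with $0\in P$ and $|P|\ge3$, and let $\kappa>0$. The following are equivalent.
\begin{enumerate}[(i)]
\item For every ergodic $\Z^d$-system, every $A\in\mX$, and every $\eps>0$, the set
$$\Big\{n\in\Z:\mu\Big(\bigcap_{v\in P}T_{nv}^{-1}A\Big)>\mu(A)^\kappa-\eps\Big\}$$
is syndetic.
\item The set in (i) always contains a nonzero element.
\item For all $\alpha,\eps>0$ and all large $N$, every $E\subseteq[N]^d$ with $|E|\ge\alpha N^d$ admits $n\ne0$ with
$$\left|\{x\in\Z^d:x+nP\subseteq E\}\right|>(\alpha^\kappa-\eps)N^d.$$
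\end{enumerate}
Moreover, if $\kappa(P)\le\infty$ is the infimum of the exponents with these properties, then
$$\lim_{\alpha\to0}\frac{\log\epdd_P(\alpha)}{\log\alpha}=\lim_{\alpha\to0}\frac{\log\pdd_P(\alpha)}{\log\alpha}=\kappa(P).$$
\end{thm}

Thus Theorems \ref{bhk} and \ref{gt} follow from each other, as do the ergodic and finitary bounds $\alpha^4$ for corners. All lower bounds on exponents proved for finite sets in \cite{SSZ} hold for ergodic systems. It also follows that a lower bound $\alpha^{\kappa+o(1)}$ as $\alpha\to0$, in either setting, improves itself to $\alpha^\kappa$ for every $\alpha$ in both.

When $r\ge2$, a single popular difference can occur for reasons that have nothing to do with syndeticity (Example \ref{special}), so we ask for a positive proportion of differences. We also consider differences in Bohr sets. For a real matrix $Y$, let $\|Y\|$ be the largest distance from an entry of $Y$ to $\Z$. For a row vector $\theta\in\R^s$ and $\rho>0$, put
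$$B(\theta,\rho)=\{n\in\Z^r:\|n\theta\|<\rho\},$$
where $n$ is a column vector, so that $n\theta$ is an $r\times s$ matrix.

\begin{defn}
Let $\M$ be a pattern and $\alpha\in(0,1)$. Each quantity below is the supremum of all $\beta$ with the stated property.
\begin{itemize}
\item $\pdd^+_\M(\alpha)$: there are $\delta>0$ and $N_0$ such that, if $N\ge N_0$ and $E\subseteq[N]^d$ has $|E|\ge\alpha N^d$, then $I_E(n)>\beta$ for at least $\delta N^r$ values $n\in\Z^r$.
\item $\pddB_\M(\alpha)$: for all $s$ and $\rho$ there are $\delta>0$ and $N_0$ such that, for $N$ and $E$ as above and every $\theta\in\R^s$, one has $I_E(n)>\beta$ for at least $\delta N^r$ values $n\in B(\theta,\rho)$.
\item $\epddB_\M(\alpha)$: the set $\{n\in B(\theta,\rho):I_A(n)>\beta\}$ is syndetic for all $\theta$ and $\rho$ whenever the system is ergodic and $\mu(A)\ge\alpha$.
\end{itemize}
\end{defn}

\begin{thm}\label{matrix}
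For every pattern $\M$ there is $c>0$ such that, for all $\alpha\in(0,1)$,
$$\pddB_\M(\alpha)=\epddB_\M(\alpha)\qquad\text{and}\qquad\epdd_\M(c\alpha)\le\pdd^+_\M(\alpha)\le\epdd_\M(\alpha).$$
\end{thm}

We do not know whether one can take $c=1$, so the second part of Question \ref{question} remains open in its unlocalized, exact form. For power bounds the constant can be removed under the following hypothesis. We say that $\M$ has a \emph{collinear quotient} if there are a surjective homomorphism $u:\Z^d\to\Z$, a homomorphism $\ell:\Z^r\to\Z$, and integers $a_0,\dots,a_k$ taking at least three values, such that $u\circ M_i=a_i\ell$ for all $i$. Every $P$ as in Theorem \ref{main} has one: take $u$ injective on $P$. Every pattern with $k\ge2$ acquires one when an extra coordinate is added.

\begin{thm}\label{collinear}
Let $\M$ be a pattern with a collinear quotient and let $\kappa>0$. If one of the functions $\epdd_\M$, $\epddB_\M$, $\pdd^+_\M$, $\pddB_\M$ is at least $\alpha^\kappa$ for all $\alpha\in(0,1)$, then so are the other three.
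\end{thm}

In finite groups no such hypothesis is needed. For a finite abelian group $G$, a set $E\subseteq G^d$, and $g\in G^r$, let $I_E(g)$ be the density of $\bigcap_i(E-M_ig)$ in $G^d$.

\begin{thm}\label{rough}
Let $\M$ be a pattern with $\epdd_\M(\alpha)\ge\alpha^\kappa$ for all $\alpha\in(0,1)$. For every $\eps>0$ there are $\delta>0$ and $p_0$ with the following property. If $G$ is a finite abelian group whose order has no prime factor below $p_0$, and $E\subseteq G^d$ has density $\alpha$, then $I_E(g)>\alpha^\kappa-\eps$ for at least $\delta|G|^r$ elements $g\in G^r$.
\end{thm}

To allow small torsion we use actions of infinitely generated groups. Let $R$ be a nonzero countable ring with identity, let $R^\infty=\bigoplus_{j\ge1}R$, and let $M_0=0,M_1,\dots,M_k$ be $d\times r$ matrices over $R$. Define $\epdd_{\M,R}$ as before, using ergodic $(R^\infty)^d$-systems and differences in $(R^\infty)^r$. Let $\pdd^+_{\M,R}(\alpha)$ be the supremum of all $\beta$ for which there is $\delta>0$ such that, for every finite left $R$-module $G$ and every $E\subseteq G^d$ of density at least $\alpha$, one has $I_E(g)>\beta$ for at least $\delta|G|^r$ elements $g$.

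\begin{thm}\label{modules}
One has $\pdd^+_{\M,R}\ge\epdd_{\M,R}$, with equality if $R$ is finite.
\end{thm}

For $R=\F_p$, this identifies the ergodic problem studied in \cite{BTZ} with the finite field problem studied in \cite{Man,BSST}, in its positive proportion form.

\subsection{Applications to 3-point configurations}

Ackelsberg, building on \cite{ABS}, proved the following.

\begin{thm}[\cite{Ack}, Subsection 1.2]\label{ack}
Let $\varphi,\psi$ be endomorphisms of a countable abelian group $G$ such that $\psi-\varphi$ is injective and has image of finite index. For every ergodic $G$-system, every $A\in\mX$, and every $\eps>0$, the set
$$\left\{g\in G:\mu\left(A\cap T_{\varphi(g)}^{-1}A\cap T_{\psi(g)}^{-1}A\right)>\mu(A)^3-\eps\right\}$$
is syndetic.
\end{thm}

Our results convert this statement into its finitary forms.

\begin{cor}\label{threepoint}
Let $\alpha\in(0,1)$ and $\eps>0$.
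\begin{enumerate}[(1)]
\item Let $M_1,M_2$ be $d\times d$ integer matrices with $M_2-M_1$ nonsingular. There is $\delta>0$ such that, for large $N$ and every $E\subseteq[N]^d$ with $|E|\ge\alpha N^d$, at least $\delta N^d$ vectors $n\in\Z^d$ satisfy
$$\left|\{x:\{x,x+M_1n,x+M_2n\}\subseteq E\}\right|>(\alpha^3-\eps)N^d.$$
\item There is $\delta=\delta(\alpha,\eps)>0$ such that, if $G$ is a finite abelian group, $\varphi,\psi$ are endomorphisms with $\psi-\varphi$ invertible, and $E\subseteq G$ has $|E|\ge\alpha|G|$, then at least $\delta|G|$ elements $g\in G$ satisfy
$$\left|\{x:\{x,x+\varphi(g),x+\psi(g)\}\subseteq E\}\right|>(\alpha^3-\eps)|G|.$$
\end{enumerate}
\end{cor}

This proves both conjectures in \cite[Subsection 1.3]{Ack}. The kernel of a nonzero matrix contains only $O(N^{d-1})$ vectors of size $O(N)$, so the case $d=2$ of (1) also proves \cite[Conjecture 7.6]{ABS}. The corollary was known when all three maps are invertible \cite{BSST}, and the conjecture from \cite{ABS} was known when $M_1$ and $M_2$ both have rank one \cite[Theorem 7.5]{ABS}.

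\subsection{Geometric progressions}

By \cite[Theorem 1.13]{ABS}, the configuration $\{x,xy^k,xy^{k+1}\}$ obeys a Khintchine-type theorem with exponent $3$ in $(\Q_{>0},\cdot)$. In \cite[Subsection 8.4]{ABS} it is asked whether the finitary version holds in the boxes
$$\Pi_n=\{p_1^{r_1}\cdots p_n^{r_n}:0\le r_i\le n\},$$
where $p_1,p_2,\dots$ are the primes. It does not.

\begin{thm}\label{geometric}
Let $k,l\in\N$. There is $\delta\in(0,\frac18]$ such that, for all large $n$, some $E\subseteq\Pi_n$ with $|E|\ge\delta|\Pi_n|$ satisfies
$$\left|\{x:\{x,xy^k,xy^{k+1}\}\subseteq E\}\right|\le\delta^l|\Pi_n|$$
for every $y\in\Q_{>0}\setminus\{1\}$.
\end{thm}

Since $(\Pi_n)$ is a F{\o}lner sequence, the correspondence principle does not extend to all F{\o}lner sequences in all abelian groups.

\subsection{Preliminary remarks on the proofs}

The main task is to build an ergodic system out of finite sets that have few popular differences. The closest earlier idea is that of Tao and Ziegler \cite{TZ}, extended by Jamneshan and Tao \cite{JT}. In their work on Gowers norms, they let an infinitely generated group act on a finite group through randomly chosen elements. The inequality in Theorem \ref{modules} is a direct use of this idea. An action of a group of infinite rank is of no help in applying a theorem about $\Z^d$-systems, however, and three further steps are needed.

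The first is that $D=d+r$ random elements suffice. The resulting action of $\Z^{d\times D}$ need not be ergodic. But any one difference uses up only $r$ of the $D$ random directions, and the remaining ones force almost all ergodic components to give the same value of $I_A$ at that difference.

The second is to pass from $\Z^{d\times D}$ to $\Z^d$, by suspending the action and restricting it to a generic copy of $\Z^d$, as in Pugh and Shub \cite{PS}. The rounding errors vanish on a Bohr set of bounded rank. This proves Theorem \ref{matrix}.

The third is a tensor power argument that removes the constant $c$. A $K$-th power multiplies the rank of a Bohr set by $K$, and discarding such a Bohr set costs a factor exponential in $K$, which is too much. We therefore replace the Bohr set by a finite mixture of ergodic systems. The $K$-th power of the mixture has $e^{O(K)}$ components, and a Behrend set merges them at a cost of only $e^{-O(\sqrt K)}$. The mixture must work for almost all differences at once, since an exceptional set of small positive density could be syndetic. This uniformity comes from the Aldous--Hoover theorem.

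\subsection{Structure of the paper}

Section \ref{prelim} collects the tools. Section \ref{easy} constructs finite sets from systems. Section \ref{hard} goes the other way and proves Theorems \ref{matrix} and \ref{rough}. The regularity statement is established in Section \ref{sec:reg} and is used in Section \ref{sec:main} to prove Theorems \ref{collinear} and \ref{main}. Section \ref{sec:modules} contains Theorem \ref{modules} and Corollary \ref{threepoint}. In Section \ref{sec:limits} we prove Theorem \ref{geometric} and close with examples and questions.

\section{Preliminaries}\label{prelim}

In Sections \ref{prelim}--\ref{sec:main} the pattern $\M$ is fixed and is usually dropped from the notation. We write $|Y|$ for the largest absolute value of an entry of $Y$, and fix $C_\M\ge1$ such that $|M_iY|\le C_\M|Y|$ for all $i$ and $Y$. Since the $M_i$ have no common kernel, there are $r\times d$ integer matrices $M_i'$ and $Q_\M\in\N$ with
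\begin{equation}\label{leftinverse}
\sum_{i=0}^kM_i'M_i=Q_\M\cdot\mathrm{Id}.
\end{equation}
In particular, if $E\subseteq[N]^d$ and $I_E(n)>0$, then $|n|=O(N)$.

\subsection{Uniform Ces\`aro limits}

Let $\Gamma$ be a countable abelian group. We write $\UC_{n\in\Gamma}c(n)$ for the common limit of the averages of $c$ along all F{\o}lner sequences in $\Gamma$, when it exists. A set is \emph{negligible} if its indicator has uniform Ces\`aro limit $0$. A negligible set is not syndetic.

\begin{thm}[\cite{Austin,ZK}]\label{convergence}
Let $\varphi_0,\dots,\varphi_j:\Gamma\to G$ be homomorphisms of countable abelian groups, let $\X$ be a $G$-system, and let $f_0,\dots,f_j\in L^\infty(\mu)$. Then the sequence $n\mapsto\int\prod_iT_{\varphi_i(n)}f_i\,d\mu$ has a uniform Ces\`aro limit.
\end{thm}

We call these \emph{correlation sequences}. Characters of $\Gamma$ are correlation sequences. So is any product of correlation sequences, as one sees by taking a product of systems.

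\subsection{Ultraproducts}\label{ultra}

Fix a nonprincipal ultrafilter $\mU$ on $\N$, and let $V$ be the ultraproduct of finite abelian groups $V_j$. Each power $V^a$ carries its complete Loeb probability measure, which we denote by $m$. We use the following standard facts; see, e.g., \cite{ES}.
\begin{itemize}
\item The ultraproduct of sets $E_j\subseteq V_j^a$ is measurable, with measure $\lim_\mU|E_j|/|V_j|^a$.
\item Translations, and ultraproducts of surjective homomorphisms $V_j^a\to V_j^b$, are measurable and measure-preserving.
\item Fubini's theorem holds for bounded measurable functions on $V^{a+b}=V^a\times V^b$.
\end{itemize}
For measurable $E\subseteq V^d$, $g\in V^r$, and $x\in V^d$, put
$$F_E(g,x)=\prod_{i=0}^k\ind_E(x+M_ig),\qquad I_E(g)=\int F_E(g,x)\,dx.$$
We use the notation $F_E$ in finite groups too. If $E$ is the ultraproduct of sets $E_j$ and $g$ is represented by $(g_j)$, then $I_E(g)=\lim_\mU I_{E_j}(g_j)$.

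Call $V$ \emph{rough} if each prime divides only finitely many of the orders $|V_j|$. Then $V$ is a vector space over $\Q$, and every $b\times a$ integer matrix of rank $b$ induces a measure-preserving map $V^a\to V^b$.

\begin{defn}
A \emph{compact quotient} of a rough ultraproduct $V$ is a measure-preserving homomorphism $\pi:V\to Z$, where $Z$ is the Pontryagin dual of a countable $\Q$-vector space, equipped with its Haar measure (also denoted by $m$). The trivial group is allowed.
\end{defn}

We apply $\pi$ to vectors coordinatewise. A nonsingular $a\times a$ integer matrix acts on $Z^a$ as a topological automorphism.

Given a compact quotient, the map $(g,x)\mapsto(g,\pi x)$ sends $m$ to the product measure on $V^r\times Z^d$. Let $\phi_E:V^r\times Z^d\to[0,1]$ be a product-measurable function such that $\phi_E(g,\pi x)$ is the conditional expectation of $F_E$ with respect to this map, and put
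$$F_E^\perp(g,x)=F_E(g,x)-\phi_E(g,\pi x).$$
As $Z^d$ has countably many characters, Fubini's theorem shows that for almost every $g$,
\begin{equation}\label{perp}
\int F_E^\perp(g,x)f(\pi x)\,dx=0\qquad\text{for all }f\in L^2(Z^d).
\end{equation}
In particular, $I_E(g)=\int\phi_E(g,t)\,dt$ for almost every $g$.

\subsection{Two combinatorial lemmas}

\begin{lem}\label{rank}
Let $D\ge r+d$, and let $\nu$ be an $r\times D$ integer matrix of rank $r$. If $w,w'$ are independent and uniform in $[H]^{d\times D}$, then the $r+d$ rows of $\nu$ and $w-w'$ are linearly dependent with probability at most $dH^{r+d-1-D}$.
\end{lem}

\begin{proof}
Fix $w'$ and reveal the rows of $w$ in turn. A row creates a dependence only if it falls in a given affine subspace of dimension at most $r+d-1$. Such a subspace contains at most $H^{r+d-1}$ points of $[H]^D$.
\end{proof}

\begin{lem}[Behrend]\label{behrend}
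Let $a_0,\dots,a_k$ be integers taking at least three values. There is $C>0$ such that, for every $J\ge2$, there are a prime $\wp\le Je^{C\sqrt{\log J}}$ and a set $S\subseteq[\wp]$ of size $J$ with the following property: if $y,h\in\Z$ and $y+a_ih\in S+\wp\Z$ for all $i$, then $\wp\mid h$.
\end{lem}

\begin{proof}
Let $a<b<c$ be three of the values. Behrend's construction \cite{Beh} (see also \cite{Ruzsa}) gives $H\le Je^{O(\sqrt{\log J})}$ and a set $S\subseteq[H]$ of size $J$ in which the equation $(c-b)y_1+(b-a)y_3=(c-a)y_2$ has only constant solutions. Take a prime $\wp$ between $2(c-a)H$ and $4(c-a)H$. A solution modulo $\wp$ in $S$ is then a solution in $\Z$. Since $(y+ah,y+bh,y+ch)$ solves the equation, we get $\wp\mid(b-a)h$, and so $\wp\mid h$.
\end{proof}

\section{From ergodic systems to finite sets}\label{easy}

The finite sets will be pieces of orbits. The point to check is that the ergodic theorem remains valid for most differences of the same size as the piece. We deduce this from the ``Fubini'' property of uniform Ces\`aro limits, in the spirit of \cite{BL}. In the next two lemmas, $M_0=0,M_1,\dots,M_k:\Gamma\to G$ may be homomorphisms between any countable abelian groups.

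\begin{lem}\label{orbit}
Let $\X$ be an ergodic $G$-system and $A\in\mX$. Let $(\Phi_N)$ and $(\Psi_N)$ be F{\o}lner sequences in $G$ and $\Gamma$. There are sets $E_N\subseteq\Phi_N$ with $|E_N|\ge\mu(A)|\Phi_N|$ such that
$$\E_{n\in\Psi_N}\Big(\frac{\left|\bigcap_i(E_N-M_in)\right|}{|\Phi_N|}-I_A(n)\Big)_+\longrightarrow0.$$
\end{lem}

\begin{proof}
Put $F_n=\prod_iT_{M_in}\ind_A$ and
$$c(n,v,v')=\int T_vF_n\cdot T_{v'}F_n\,d\mu-I_A(n)^2.$$
By Theorem \ref{convergence}, $c$ has a uniform Ces\`aro limit on $\Gamma\times G\times G$. For fixed $n$, ergodicity gives
$$\E_{v,v'\in\Phi_{N'}}c(n,v,v')=\left\|\E_{v\in\Phi_{N'}}T_vF_n-I_A(n)\right\|_{L^2}^2\longrightarrow0\qquad(N'\to\infty).$$
Averaging over $\Psi_N\times\Phi_{N'}\times\Phi_{N'}$, with $N'$ growing fast enough in terms of $N$, shows that the limit is $0$. Averaging over $\Psi_N\times\Phi_N\times\Phi_N$ instead, we obtain
$$\int\E_{n\in\Psi_N}\left|\E_{v\in\Phi_N}F_n(T_vx)-I_A(n)\right|^2d\mu(x)\longrightarrow0.$$
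Also $\E_{v\in\Phi_N}T_v\ind_A\to\mu(A)$ in $L^2$. Hence there are points $x_N$ at which both errors tend to $0$. The set $\{v\in\Phi_N:T_vx_N\in A\}$ has density $\mu(A)+o(1)$ in $\Phi_N$, and it contains at most $\sum_{v\in\Phi_N}F_n(T_vx_N)$ configurations with difference $n$. Adding $o(|\Phi_N|)$ points gives $E_N$.
\end{proof}

\begin{lem}\label{negligible}
Let $A$ be a set in a $G$-system and $\beta<\beta'$. If $\{n:I_A(n)>\beta\}$ is not syndetic, then $\{n:I_A(n)>\beta'\}$ is negligible. If $\Gamma=\Z^r$ and $\{n\in B(\theta,\rho):I_A(n)>\beta\}$ is not syndetic, then $\{n\in B(\theta,\rho/2):I_A(n)>\beta'\}$ is negligible.
\end{lem}

\begin{proof}
We prove the second claim; the first is the same without the cutoff. Let $\eta:\T^{r\times s}\to[0,1]$ be continuous, equal to $1$ where $\|\cdot\|\le\rho/2$ and to $0$ where $\|\cdot\|\ge\rho$. By the Stone--Weierstrass theorem, $(I_A(n)-\beta)_+\,\eta(n\theta)$ is a uniform limit of linear combinations of correlation sequences, so it has a uniform Ces\`aro limit. Its support is not syndetic, so it vanishes on a translate of every finite set, and hence on some F{\o}lner sequence. The limit is therefore $0$.
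\end{proof}

\begin{prop}\label{upper}
For all $\alpha\in(0,1)$, one has $\pddB(\alpha)\le\epddB(\alpha)$ and $\pdd^+(\alpha)\le\epdd(\alpha)$.
\end{prop}

\begin{proof}
Let $\epddB(\alpha)<\beta<\beta'<\beta''$. There are an ergodic system, a set $A$ with $\mu(A)\ge\alpha$, and $\theta,\rho$ such that $\{n\in B(\theta,\rho):I_A(n)>\beta\}$ is not syndetic. Apply Lemma \ref{orbit} with $\Phi_N=[N]^d$ and $\Psi_N=\{n:|n|\le CN\}$, where $C$ is so large that $I_{E_N}$ vanishes outside $\Psi_N$. By Lemma \ref{negligible}, only $o(N^r)$ elements $n\in B(\theta,\rho/2)$ have $I_{E_N}(n)>\beta''$. Thus $\pddB(\alpha)\le\beta''$. The same argument with $\theta=0$ proves the second inequality.
\end{proof}

\section{From finite sets to ergodic systems}\label{hard}

Put $D=d+r$ and $\Lambda=\Z^{d\times D}$, and let $\mN$ be the set of $r\times D$ integer matrices of rank $r$. For a set $A$ in a $\Lambda$-system and $\nu\in\Z^{r\times D}$, write
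$$F_\nu=\prod_{i=0}^kT_{M_i\nu}\ind_A,\qquad I_A(\nu)=\int F_\nu\,d\mu.$$
A column $q\in V^D$ determines elements $wq\in V^d$ for $w\in\Lambda$, and $\nu q\in V^r$. Let $\Phi_j=[4^j]^{d\times D}$, which is a F{\o}lner sequence in $\Lambda$.

\subsection{Sampling a lattice}

\begin{lem}\label{sampling}
Let $V$ be rough, with a compact quotient $\pi:V\to Z$. Let $\mathcal E$ be a finite family of measurable subsets of $V^d$, and let $V_0\subseteq V^r$ be a null set. There are constants $(C_\nu)_{\nu\in\mN}$ with the following property. For every nonempty open $O\subseteq Z^D$ there is $q\in\pi^{-1}(O)$ such that, for all $\nu\in\mN$, $E\in\mathcal E$, and $j\ge1$, one has $\nu q\notin V_0$ and
\begin{equation}\label{variance}
\int\left|\E_{w\in\Phi_j}F_E^\perp(\nu q,x+wq)\right|^2dx\le C_\nu2^{-j}.
\end{equation}
\end{lem}

It is important that $C_\nu$ does not depend on $O$.

\begin{proof}
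Choose $q$ at random according to $m$ conditioned on $\pi^{-1}(O)$. The map $q\mapsto\nu q$ preserves $m$, so almost surely $\nu q\notin V_0$ for all $\nu\in\mN$. The left side of \eqref{variance} is the average over $w,w'\in\Phi_j$ of
\begin{equation}\label{cross}
\int F_E^\perp(\nu q,x)\,F_E^\perp(\nu q,x+(w-w')q)\,dx.
\end{equation}
Suppose that the $D\times D$ matrix $Y$ formed by the rows of $\nu$ and $w-w'$ is nonsingular. Then $q\mapsto(g,h)=Yq$ preserves $m$, and $\ind_O(\pi q)=\ind_{YO}(\pi g,\pi h)$. So the expectation of \eqref{cross} is
$$\frac1{m(O)}\iint F_E^\perp(g,x)\left(\int\ind_{YO}(\pi g,\pi y-\pi x)\,F_E^\perp(g,y)\,dy\right)dx\,dg,$$
which vanishes by \eqref{perp}. By Lemma \ref{rank}, the remaining pairs form a proportion at most $d4^{-j}$, and for them \eqref{cross} is at most $1$. By Markov's inequality, \eqref{variance} fails with probability at most $d2^{-j}/C_\nu$. It suffices to choose the constants so that $d|\mathcal E|\sum_\nu C_\nu^{-1}<1$.
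\end{proof}

\begin{prop}\label{lattice}
Let $V$ be rough, let $E\subseteq V^d$ be measurable, and let $V_0\subseteq V^r$ be null. There are $q\in V^D$, an ergodic $\Lambda$-system, and a set $A$ of measure at least $m(E)$ such that
$$\nu q\notin V_0\quad\text{and}\quad I_A(\nu)=I_E(\nu q)\qquad\text{for all }\nu\in\mN.$$
\end{prop}

\begin{proof}
Apply Lemma \ref{sampling} with $Z$ trivial, so that $F_E^\perp(g,x)=F_E(g,x)-I_E(g)$. Let $\mu$ be the image of $m$ under
\begin{equation}\label{coding}
V^d\to\{0,1\}^\Lambda,\qquad x\mapsto\left(\ind_E(x+wq)\right)_{w\in\Lambda},
\end{equation}
and let $A=\{\omega:\omega_0=1\}$. The measure $\mu$ is shift-invariant, $\mu(A)=m(E)$, and $T_wF_\nu$ pulls back to $F_E(\nu q,x+wq)$. Let $\mI$ be the $\sigma$-algebra of invariant sets. By \eqref{variance} and the mean ergodic theorem, $\E(F_\nu\mid\mI)$ is the constant $I_E(\nu q)$. Hence almost every ergodic component of $\mu$ gives $F_\nu$ this integral, for all $\nu\in\mN$. One of these components gives $A$ measure at least $m(E)$.
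\end{proof}

\subsection{Descending to $\Z^d$}

Let $\X$ be a $\Lambda$-system. Its suspension is the action of $\R^{d\times D}$ on $X\times[0,1)^{d\times D}$ in which $y$ acts by
$$(x,t)\mapsto\left(T_{\lfloor t+y\rfloor}x,\{t+y\}\right),$$
with integer and fractional parts taken entrywise. For a row vector $\gamma\in\R^D$, let $\X^\gamma$ be the $\Z^d$-system in which $v$ acts as $y=v\gamma$. For $A\in\mX$ and $0<\tau<\frac12$, put $A^\tau=A\times[\tau,1-\tau]^{d\times D}$. For $n\in\Z^r$, let $\langle n\gamma\rangle$ be an integer matrix nearest to $n\gamma$, and put
$$\mS_\gamma=\{n\in\Z^r:\langle n\gamma\rangle\notin\mN\}.$$

\begin{lem}\label{descent}
Let $\X$ be an ergodic $\Lambda$-system. For almost every $\gamma\in[1,2]^D$:
\begin{enumerate}[(i)]
\item $\X^\gamma$ is totally ergodic;
\item $I_{A^\tau}(n)\le I_A(\langle n\gamma\rangle)$ for all $A$, $\tau$, and $n\in B(\gamma,\tau/C_\M)$;
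\item $\mS_\gamma$ is negligible, and $\mS_\gamma=\{0\}$ if $r=1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The suspension is ergodic. So its maximal spectral type $\sigma$ on the orthogonal complement of the constants is a finite measure on $\R^{d\times D}\setminus\{0\}$. The subgroup $Q\Z^d$ acts ergodically in $\X^\gamma$ provided that
$$\sigma\left(\{\xi:Q\xi\gamma^\top\in\Z^d\}\right)=0.$$
For each $\xi\ne0$, the set of $\gamma$ with $Q\xi\gamma^\top\in\Z^d$ is Lebesgue null. The claim follows from Fubini's theorem.

(ii) Write $n\gamma=\nu+e$ with $\nu=\langle n\gamma\rangle$ and $|e|<\tau/C_\M$. If $t\in[\tau,1-\tau]^{d\times D}$, then $\lfloor t+M_in\gamma\rfloor=M_i\nu$ for every $i$. Thus, if $(x,t)$ is counted by $I_{A^\tau}(n)$, then $x$ is counted by $I_A(\nu)$.

(iii) We may assume that $1,\gamma_1,\dots,\gamma_D$ are linearly independent over $\Q$. Write $n\gamma=\nu+e$ again, now with $|e|\le\frac12$, and denote columns by subscripts. Then
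$$\gamma_D\nu_j-\gamma_j\nu_D=\gamma_je_D-\gamma_De_j\qquad(1\le j\le r).$$
If $\nu$ has rank less than $r$, the determinant of these $r$ vectors is zero. As $r<D$, this determinant is a nonzero polynomial in $e$. So $n\gamma$ lies, modulo $1$, in a fixed closed null subset of $\T^{r\times D}$. The sequence $n\mapsto n\gamma$ is equidistributed in this torus along every F{\o}lner sequence, and hence $\mS_\gamma$ is negligible. If $r=1$ and $n\ne0$, then $\langle n\gamma\rangle\ne0$ because $\gamma_1\ge1$.
\end{proof}

The next lemma discards all differences outside a Bohr set.

\begin{lem}\label{cutoff}
For all $s$ and $\rho$ there is $c=c(\M,s,\rho)>0$ with the following property. For every ergodic $\Z^d$-system, every $A\in\mX$, and every $\theta\in\R^s$, there is a set $A'$ of measure at least $c\mu(A)$ in an ergodic extension such that $I_{A'}\le I_A\cdot\ind_{B(\theta,\rho)}$.
\end{lem}

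\begin{proof}
Let $v\in\Z^d$ act on $\T^{d\times s}$ by adding $v\theta/Q_\M$. In the product system let $A'=A\times[0,\rho']^{d\times s}$, with $\rho'$ small. Almost every ergodic component of the product projects onto $\mu$, and one of these gives $A'$ measure at least $(\rho')^{ds}\mu(A)$. In this component $I_{A'}\le I_A$. If $I_{A'}(n)>0$, then $\|M_in\theta/Q_\M\|\le\rho'$ for all $i$, and \eqref{leftinverse} gives $\|n\theta\|=O_\M(\rho')$. Choose $\rho'$ so that this is less than $\rho$.
\end{proof}

\subsection{Proofs of Theorems \ref{matrix} and \ref{rough}}

We first move from cubes to finite fields. A homomorphism $\chi:V\to\T^{s+1}$, whose values are rows, is extended coordinatewise to a map $V^a\to\T^{a\times(s+1)}$.

\begin{lem}\label{embedding}
Let $\beta>\pddB(\alpha)$ and $0<\tau<\frac12$. There are a rough ultraproduct $V$, a measurable set $E\subseteq V^d$, a homomorphism $\chi:V\to\T^{s+1}$, and $0<\rho_1\le\tau/C_\M$ such that $m(E)\ge(1+2\tau)^{-d}\alpha$ and
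\begin{equation}\label{unpopular}
I_E(g)\le\beta\qquad\text{for almost every }g\in V^r\text{ with }\|\chi(g)\|<\rho_1.
\end{equation}
The map $\chi$ is the composition of a nontrivial compact quotient $\pi:V\to Z$ with a continuous homomorphism. If $\beta>\pdd^+(\alpha)$, one can take $s=1$ and $\rho_1=\tau/(3C_\M)$.
\end{lem}

\begin{proof}
There are $s$, $\rho$, a sequence $N_j\to\infty$, vectors $\theta_j\in\R^s$, and sets $E_j\subseteq[N_j]^d$ of density at least $\alpha$ such that only $o(N_j^r)$ elements $n\in B(\theta_j,\rho)$ have $I_{E_j}(n)>\beta$. If $\beta>\pdd^+(\alpha)$, we take $s=1$, $\rho=1$, and $\theta_j=0$. Put $\rho_1=\min\{\rho/2,\tau/(3C_\M)\}$.

For large $j$, choose a prime $p_j$ between $(1+\tau)N_j$ and $(1+2\tau)N_j$, and regard $E_j$ as a subset of $\F_{p_j}^d$. Let $b_j=(1,\lfloor p_j\theta_j\rfloor)\in\Z^{s+1}$. Suppose that $g\in\F_{p_j}^r$ satisfies $\|gb_j/p_j\|<\rho_1$. Then $g$ has a representative $n\in\Z^r$ with $|n|<\rho_1p_j$, and $\|n\theta_j\|<2\rho_1\le\rho$. Also $|M_in|<\tau N_j$, so a configuration in $E_j$ with difference $g$ cannot wrap around modulo $p_j$. Therefore $I_{E_j}(g)\le\beta$ for all but $o(p_j^r)$ such $g$.

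Let $V$ and $E$ be the ultraproducts of the $\F_{p_j}$ and the $E_j$, and let $\chi(y)=\lim_\mU y_jb_j/p_j$. Then \eqref{unpopular} holds. The coordinates of $(b_j)$ define $s+1$ elements of $V$. Let $Z$ be the dual of their $\Q$-span, and define $\pi(y)(b)=\lim_\mU y_jb^{(j)}/p_j\in\T$ for $b=(b^{(j)})$ in this span. Every nontrivial character of $Z$ pulls back to a measurable function of mean zero, so $\pi$ preserves measure. Clearly $\chi$ factors through $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{matrix}]
By Proposition \ref{upper}, it remains to prove $\epddB(\alpha)\le\pddB(\alpha)$ and $\epdd(c\alpha)\le\pdd^+(\alpha)$.

Let $\beta>\pddB(\alpha)$ and $0<\tau<\frac12$. Take $V,E,\chi,\rho_1$ from Lemma \ref{embedding}. Apply Proposition \ref{lattice}, with $V_0$ the exceptional set in \eqref{unpopular}, to get $q$, $\X$, and $A$. Let $\Theta\in[0,1)^{D\times(s+1)}$ represent $\chi(q)$. Since $\chi(\nu q)=\nu\Theta$ modulo $1$,
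$$I_A(\nu)\le\beta\qquad\text{whenever }\nu\in\mN\text{ and }\|\nu\Theta\|<\rho_1.$$
Choose $\gamma$ by Lemma \ref{descent}, and put $\theta=(\gamma,\gamma\Theta)\in\R^{D+s+1}$ and $\rho_2=\rho_1/(D+1)$. For $n\in B(\theta,\rho_2)$ we have
$$\|\langle n\gamma\rangle\Theta\|\le\|n\gamma\Theta\|+D\|n\gamma\|<\rho_1.$$
Hence, in the ergodic system $\X^\gamma$,
\begin{equation}\label{localexample}
I_{A^\tau}(n)\le\beta\qquad\text{for all }n\in B(\theta,\rho_2)\setminus\mS_\gamma,
\end{equation}
and $A^\tau$ has measure at least $(1-2\tau)^{dD}(1+2\tau)^{-d}\alpha$.

The space has no atoms, so adding a set of measure $O_\M(\tau)$ to $A^\tau$ brings its measure up to $\alpha$. This changes each correlation by $O_\M(\tau)$. As $\mS_\gamma$ is not syndetic, $\epddB(\alpha)\le\beta+O_\M(\tau)$. Letting $\tau\to0$ proves the first inequality.

Now let $\beta>\pdd^+(\alpha)$ and $\tau=\frac14$. Then $s$ and $\rho_2$ depend only on $\M$. Applying Lemma \ref{cutoff} to \eqref{localexample} gives a set of measure at least $c\alpha$ in an ergodic system, with $c=c(\M)$, whose correlations are at most $\beta$ outside $\mS_\gamma$. So $\epdd(c\alpha)\le\beta$.
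\end{proof}

\begin{proof}[Proof of Theorem \ref{rough}]
Suppose the theorem fails for some $\eps$. An ultraproduct of counterexamples with $\delta\to0$ and $p_0\to\infty$ gives a rough $V$ and a set $E\subseteq V^d$, of some measure $\alpha$, such that $I_E\le\beta:=\alpha^\kappa-\eps$ almost everywhere. Necessarily $\beta\ge0$ and $0<\alpha<1$.

For $K\in\N$, the group $V^K$ is again a rough ultraproduct. The set $E^K\subseteq(V^K)^d$ has measure $\alpha^K$, and $I_{E^K}\le\beta^K$ almost everywhere. Proposition \ref{lattice}, Lemma \ref{descent} with $\tau=\frac14$, and Lemma \ref{cutoff} give $\epdd(c\alpha^K)\le\beta^K$, where $c$ does not depend on $K$. Thus $c^\kappa\alpha^{\kappa K}\le\beta^K$ for all $K$, which is impossible.
\end{proof}

\section{Regularity along a compact quotient}\label{sec:reg}

Throughout this section $V$ is rough and $\pi:V\to Z$ is a compact quotient. For each fixed $g$, the function $\phi_E(g,\cdot)$ is close in $L^1$ to its local averages at a small enough scale. We show that a single scale works for almost every $g$, and that the error is controlled by a single function on $Z^d$. For an open neighborhood $U$ of $0$ in $Z^d$, put
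$$\phi_E^U(g,t)=\frac1{m(U)}\int_U\phi_E(g,t+h)\,dh.$$

\begin{prop}\label{regularity}
Let $E\subseteq V^d$ be measurable and $\eps>0$. There are an open neighborhood $U$ of $0$ in $Z^d$ and a Borel function $e:Z^d\to[0,\infty)$ with $\int e\,dm\le\eps$ such that
$$\left|\phi_E(g,t)-\phi_E^U(g,t)\right|\le\sum_{i=0}^ke(t+M_i\pi g)$$
for almost every $(g,t)\in V^r\times Z^d$.
\end{prop}

\subsection{Exchangeable arrays}

Let $\Omega$ be a finite set. A random array $(\Xi_{\mathbf j})_{\mathbf j\in\N^\Omega}$ is \emph{separately exchangeable} if its law does not change when a finitely supported permutation of $\N$ is applied to any one of the indices.

\begin{thm}[Aldous--Hoover; see \cite{Kall}, Corollary 7.23]\label{AH}
Let $(\Xi_{\mathbf j})$ be a separately exchangeable array with values in a compact metric space. There is a Borel function $\Upsilon$ such that the array has the same law as
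$$\Big(\Upsilon\big((\xi_{I,\mathbf j|_I})_{I\subseteq\Omega}\big)\Big)_{\mathbf j\in\N^\Omega},$$
where the variables $\xi_{I,\mathbf i}$, for $I\subseteq\Omega$ and $\mathbf i\in\N^I$, are independent and uniform in $[0,1]$.
\end{thm}

\subsection{Proof of Proposition \ref{regularity}}

Our aim is a probability space on which $t$ can be translated continuously, without changing the information carried by $g$ and without mixing the $k+1$ points of the configuration.

\emph{Step 1: recording the difference.}
Let $\mathcal B$ be the set of $[0,1]$-valued elements of $L^2(Z^d)$ with the weak topology. It is compact and metrizable. Define a measurable map
$$W:V^r\to\mathcal B\times Z^r,\qquad W(g)=(\phi_E(g,\cdot),\pi g).$$
Fix a Borel function $\widetilde\phi:(\mathcal B\times Z^r)\times Z^d\to[0,1]$ such that $\widetilde\phi((f,z),\cdot)$ represents $f$ for all $f$ and $z$. One may take the upper limit of the conditional expectations of $f$ along a refining and generating sequence of finite partitions. Then $\phi_E(g,t)=\widetilde\phi(W(g),t)$ almost everywhere.

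\emph{Step 2: simplex coordinates.}
We use the change of variables familiar from hypergraph proofs of Szemer\'edi's theorem. For $y\in V^d$ and $z_0,\dots,z_k\in V^r$, put
$$g=\sum_{j=0}^kz_j,\qquad x=y-\sum_{j=0}^kM_jz_j.$$
The map $(y,z_0,\dots,z_k)\mapsto(g,x)$ preserves measure, and $x+M_ig=y+\sum_j(M_i-M_j)z_j$ does not involve $z_i$. Consider the random variables
$$\bar y=\pi y,\qquad\bar z_i=\pi z_i,\qquad W=W(g),\qquad f_i=\ind_E(x+M_ig),$$
and let $\Xi$ be the tuple of all of them. Put $\bar g=\sum_j\bar z_j$ and $t=\bar y-\sum_jM_j\bar z_j$. Then $\bar g$ is the second component of $W$, the variable $t$ is Haar distributed and independent of $W$, and
\begin{equation}\label{condexp}
\E(f_0f_1\cdots f_k\mid W,t)=\widetilde\phi(W,t).
\end{equation}
These facts depend only on the law of $\Xi$. So does the conclusion of the proposition, which is a statement about $(W,t)$.

\emph{Step 3: a new model.}
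Let $\Omega=\{*,0,\dots,k\}$. Take independent copies $y^{(j)}$ and $z_i^{(j)}$, $j\in\N$, and let $\Xi_{\mathbf j}$ be the tuple formed from $y^{(j_*)},z_0^{(j_0)},\dots,z_k^{(j_k)}$. More precisely, any finitely many entries are defined on a finite power of $V$, their laws are consistent, and Kolmogorov's theorem provides the array. It is separately exchangeable. By Theorem \ref{AH}, we may realize $\Xi$ as a function of independent variables $(\xi_I)_{I\subseteq\Omega}$. Changing the $i$-th index of the array then amounts to resampling all $\xi_I$ with $i\in I$. Let $\mF_i$ be the $\sigma$-algebra generated by the $\xi_I$ with $i\notin I$.

A component of $\Xi$ that almost surely keeps its value when the $i$-th index changes is $\mF_i$-measurable, up to a null set. We may therefore assume the following.
\begin{enumerate}[(a)]
\item $\bar y$ is a function of $(\xi_\emptyset,\xi_{\{*\}})$, and $\bar z_i$ is a function of $(\xi_\emptyset,\xi_{\{i\}})$. The variable $W$ is $\mF_*$-measurable, and $f_i$ is $\mF_i$-measurable.
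\end{enumerate}
Let $0\le i\le k$. Two entries of the array that differ only in the $i$-th index have independent $W$-components, since $z_i$ is resampled in $g=\sum_jz_j$. In the new model these components are conditionally independent and identically distributed given $\mF_i$. So for every bounded real Borel function $\psi$,
$$\E\left(\E(\psi(W)\mid\mF_i)^2\right)=\left(\E\psi(W)\right)^2,$$
which means that $\E(\psi(W)\mid\mF_i)$ is constant. The same reasoning applies to $\bar y$ and the index $*$. Hence:
\begin{enumerate}[(a)]
\setcounter{enumi}{1}
\item $W$ is independent of $\mF_i$ for each $0\le i\le k$, and $\bar y$ is independent of $\xi_\emptyset$.
\end{enumerate}
The conditional law of $\xi_{\{*\}}$ given $(\xi_\emptyset,\bar y)$ can be realized by a Borel function of $\xi_\emptyset$, $\bar y$, and an independent uniform variable $\zeta$. Substituting this function, we may assume that $\xi_{\{*\}}$ is the pair $(\bar y,\zeta)\in Z^d\times[0,1]$, with the product measure. The $\xi_I$ are still independent and (a) still holds. Property (b) also persists, because $W$ involves no $\xi_I$ with $*\in I$.

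\emph{Step 4: translating.}
For $h\in Z^d$, let $R_h$ be the transformation that adds $h$ to $\bar y$ and fixes all other coordinates. It preserves the measure and each $\mF_i$. By (a), it fixes $W$ and sends $t$ to $t+h$. Composing \eqref{condexp} with $R_h$ gives
$$\E\Big(\prod_if_i\circ R_h\Bigm|W,t\Big)=\widetilde\phi(W,t+h).$$
Put $\Delta_i=m(U)^{-1}\int_U|f_i\circ R_h-f_i|\,dh$. Translation is continuous in $L^1$, so we can choose $U$ with $\sum_i\E\Delta_i\le\eps$. Since the $f_i$ take values in $\{0,1\}$,
$$\Big|\widetilde\phi(W,t)-\frac1{m(U)}\int_U\widetilde\phi(W,t+h)\,dh\Big|\le\sum_{i=0}^k\E(\Delta_i\mid W,t).$$
Let $t_i=t+M_i\bar g=\bar y+\sum_j(M_i-M_j)\bar z_j$. The pairs $(W,t)$ and $(W,t_i)$ generate the same $\sigma$-algebra. Both $t_i$ and $\Delta_i$ are $\mF_i$-measurable, and $W$ is independent of $\mF_i$. Therefore
$$\E(\Delta_i\mid W,t)=\E(\Delta_i\mid t_i)=e_i(t_i)$$
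for a Borel function $e_i\ge0$. As $t_i$ is Haar distributed, $\int e_i\,dm=\E\Delta_i$. The proposition follows with $e=\sum_ie_i$. \qed

\subsection{Finite mixtures}

\begin{cor}\label{cells}
Suppose $Z$ is nontrivial. Let $E\subseteq V^d$ be measurable and $\eps\in(0,1)$. There are $L\ge2$, disjoint Borel sets $C_1,\dots,C_L\subseteq Z^d$ of equal measure and total measure at least $1-\eps$, and measurable functions $b_l:V^r\to[0,1]$, such that the sets $E_l=E\cap\pi^{-1}(C_l)$ satisfy
$$\phi_{E_l}(g,t)\le b_l(g)\qquad\text{and}\qquad\E_{l\in[L]}b_l(g)\le I_E(g)+\eps$$
almost everywhere.
\end{cor}

\begin{proof}
Let $\eta>0$ be small, and apply Proposition \ref{regularity} with $\eta^2$ in place of $\eps$. The set $C=\{e\le\eta\}$ has measure at least $1-\eta$. The functions $\phi_E^U(g,\cdot)$ are equicontinuous, since
$$\left|\phi_E^U(g,t)-\phi_E^U(g,t')\right|\le\frac{m(U\triangle(U+t-t'))}{m(U)}.$$
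So $C$ splits into finitely many Borel sets on each of which all these functions oscillate by at most $\eta$. Haar measure on $Z^d$ has no atoms. After discarding a set of measure at most $\eta$, we can therefore cut these sets into at least two pieces $C_l$ of equal measure. Put
$$b_l(g)=\min\Big\{1,\ \frac1{m(C_l)}\int_{C_l}\phi_E^U(g,t)\,dt+(k+2)\eta\Big\}.$$
Almost everywhere, $\phi_{E_l}(g,t)=\phi_E(g,t)\prod_i\ind_{C_l}(t+M_i\pi g)$. Where the product is nonzero, we have $t\in C_l$ and $\phi_E(g,t)\le\phi_E^U(g,t)+(k+1)\eta$. This gives the first bound. Finally, $\E_lb_l(g)\le I_E(g)/(1-2\eta)+(k+2)\eta$ almost everywhere, which gives the second for small $\eta$.
\end{proof}

By sampling $q$ with $\pi q$ close to $0$, we can turn each cell into an ergodic system of its own.

\begin{prop}\label{mixture}
For $l$ in a finite set $\mathcal L$, let $C_l\subseteq Z^d$ be a Borel set of positive measure, let $E_l\subseteq\pi^{-1}(C_l)$ be measurable, and let $b_l:V^r\to[0,1]$ be a measurable function with $\phi_{E_l}(g,t)\le b_l(g)$ almost everywhere. Suppose that $\E_{l\in\mathcal L}b_l(g)\le\beta$ for almost every $g\in\pi^{-1}(U_0)$, where $U_0$ is an open neighborhood of $0$ in $Z^r$. Then there are ergodic $\Lambda$-systems $\X_l$ and sets $A_l$ of measure at least $m(E_l)/m(C_l)$ such that
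$$\E_{l\in\mathcal L}I_{A_l}(\nu)\le\beta\qquad\text{for all }\nu\in\mN.$$
\end{prop}

\begin{proof}
Choose a null set $V_0$ such that, for $g\notin V_0$, we have $\phi_{E_l}(g,\cdot)\le b_l(g)$ almost everywhere for each $l$, and also $\E_lb_l(g)\le\beta$ if $\pi g\in U_0$. Lemma \ref{sampling} gives elements $q_i\in V^D$ with $\pi q_i\to0$ that satisfy its conclusion for the family $(E_l)$, with constants $C_\nu$ independent of $i$.

Let $\mu_{l,i}$ be the image of the normalized restriction of $m$ to $\pi^{-1}(C_l)$ under the map \eqref{coding} formed with $E_l$ and $q_i$. After passing to a subsequence, we may assume that $\mu_{l,i}\to\mu_l$ weakly and $b_l(\nu q_i)\to b_l^*(\nu)$, for all $l$ and all $\nu\in\mN$. Since $\pi(\nu q_i)\to0$, we have $\E_lb_l^*(\nu)\le\beta$.

The total variation distance between $\mu_{l,i}$ and its shift by $w$ is at most
$$\frac{m\left(C_l\triangle(C_l+w\pi q_i)\right)}{m(C_l)},$$
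which tends to $0$. So $\mu_l$ is invariant. The set $A=\{\omega:\omega_0=1\}$ has $\mu_l(A)=m(E_l)/m(C_l)$.

For almost every $x$ we have $F_{E_l}(\nu q_i,x)\le b_l(\nu q_i)+F_{E_l}^\perp(\nu q_i,x)$. Using \eqref{variance} and letting $i\to\infty$, we get
$$\int\left(\E_{w\in\Phi_j}T_wF_\nu-b_l^*(\nu)\right)_+^2d\mu_l\le\frac{C_\nu2^{-j}}{m(C_l)}.$$
Letting $j\to\infty$ shows that $\E(F_\nu\mid\mI)\le b_l^*(\nu)$ holds $\mu_l$-almost everywhere. Thus almost every ergodic component of $\mu_l$ has $I_A(\nu)\le b_l^*(\nu)$ for all $\nu\in\mN$. Let $\X_l$ be such a component in which $A_l:=A$ has measure at least $\mu_l(A)$.
\end{proof}

\section{Proofs of Theorems \ref{collinear} and \ref{main}}\label{sec:main}

\subsection{Merging systems}

\begin{lem}\label{merge}
Suppose that $\M$ has a collinear quotient. There is $C=C(\M)$ with the following property. If $J\ge2$ and $A_1,\dots,A_J$ are sets of measures $\alpha_1,\dots,\alpha_J$ in totally ergodic $\Z^d$-systems $\Y_1,\dots,\Y_J$, then there is a set $A$ in an ergodic extension of $\Y_1$ with
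$$\mu(A)\ge e^{-C\sqrt{\log J}}\,\E_{j\in[J]}\alpha_j\qquad\text{and}\qquad I_A\le\E_{j\in[J]}I_{A_j}.$$
\end{lem}

\begin{proof}
Let $u\circ M_i=a_i\ell$, and take $\wp$ and $S=\{y_1,\dots,y_J\}$ from Lemma \ref{behrend}. Let $v\in\Z^d$ act on $\Z/\wp\Z$ by adding $u(v)$. Each product $\Z/\wp\Z\times\Y_j$ is ergodic, because $\wp\Z^d$ acts ergodically on $\Y_j$ and $u$ is surjective. Hence there is an ergodic component $\mu$ of $\Z/\wp\Z\times\Y_1\times\dots\times\Y_J$ that projects onto the product measure on each $\Z/\wp\Z\times\Y_j$. Put
$$A=\bigcup_{j=1}^J\{(y,x_1,\dots,x_J):y=y_j,\ x_j\in A_j\}.$$
Then $\mu(A)=\wp^{-1}\sum_j\alpha_j$. If a point with first coordinate $y$ is counted by $I_A(n)$, then $y+a_i\ell(n)\in S$ modulo $\wp$ for all $i$. So $\wp\mid\ell(n)$, and the whole configuration lies over a single $y_j$. It follows that $I_A(n)\le\wp^{-1}\sum_jI_{A_j}(n)$. We conclude using $J\le\wp\le Je^{C\sqrt{\log J}}$.
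\end{proof}

\subsection{Tensor powers}

The following proposition starts from the weakest kind of counterexample to a power bound and produces a much stronger one.

\begin{prop}\label{amplify}
Suppose that $\M$ has a collinear quotient and that $\pddB(\alpha_0)<\alpha_0^\kappa$ for some $\alpha_0\in(0,1)$. There is $\eta>0$ such that, for every sufficiently small $\alpha$, some set $A$ of measure $\alpha$ in an ergodic $\Z^d$-system satisfies
$$I_A(n)\le\alpha^{\kappa+\eta}$$
for all $n$ outside a negligible set. If $r=1$, this holds for all $n\ne0$.
\end{prop}

\begin{proof}
Choose $\beta>\pddB(\alpha_0)$ and small $\tau,\eps>0$ such that
$$\alpha_1=(1+2\tau)^{-d}\alpha_0-\eps\qquad\text{and}\qquad\beta_1=\beta+\eps$$
satisfy $\alpha_1>0$ and $\beta_1<\alpha_1^\kappa$. Lemma \ref{embedding} gives $V$, $E$, a nontrivial compact quotient $\pi:V\to Z$, and an open neighborhood $U_0$ of $0$ in $Z^r$ such that $I_E\le\beta$ almost everywhere on $\pi^{-1}(U_0)$. Take $C_l$, $E_l$, $b_l$ from Corollary \ref{cells}. Then
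$$\E_{l\in[L]}\frac{m(E_l)}{m(C_l)}\ge\sum_lm(E_l)\ge\alpha_1,\qquad\E_{l\in[L]}b_l\le\beta_1\ \text{ a.e. on }\pi^{-1}(U_0).$$

Let $K\in\N$. The group $V^K$ is a rough ultraproduct with compact quotient $Z^K$. Identify $(V^K)^a$ with $(V^a)^K$. For $\mathbf l=(l_1,\dots,l_K)\in[L]^K$, put
$$C_{\mathbf l}=\prod_jC_{l_j},\qquad E_{\mathbf l}=\prod_jE_{l_j},\qquad b_{\mathbf l}(g_1,\dots,g_K)=\prod_jb_{l_j}(g_j).$$
For almost every $\mathbf g=(g_1,\dots,g_K)$, the functions $\phi_{E_{\mathbf l}}(\mathbf g,\cdot)$ and $\bigotimes_j\phi_{E_{l_j}}(g_j,\cdot)$ have the same Fourier coefficients, by \eqref{perp}. Hence $\phi_{E_{\mathbf l}}\le b_{\mathbf l}$ almost everywhere. Moreover,
$$\E_{\mathbf l}b_{\mathbf l}(\mathbf g)=\prod_j\E_lb_l(g_j)\le\beta_1^K$$
for almost every $\mathbf g$ with all $\pi g_j\in U_0$. Proposition \ref{mixture} now gives $L^K$ ergodic $\Lambda$-systems $\X_{\mathbf l}$ and sets $A_{\mathbf l}$, of average measure at least $\alpha_1^K$, such that $\E_{\mathbf l}I_{A_{\mathbf l}}(\nu)\le\beta_1^K$ for all $\nu\in\mN$. The group $\Lambda$ does not depend on $K$.

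Choose one $\gamma$ for which Lemma \ref{descent} holds for every $\X_{\mathbf l}$. The sets $A_{\mathbf l}^{1/4}$ lie in the totally ergodic systems $\X_{\mathbf l}^\gamma$. Their average measure is at least $2^{-dD}\alpha_1^K$, and their average correlation is at most $\beta_1^K$ on $B(\gamma,1/(4C_\M))\setminus\mS_\gamma$. Apply Lemma \ref{merge} and then Lemma \ref{cutoff}. We obtain a set $A_K$ in an ergodic system without atoms such that
$$\mu(A_K)\ge c\,e^{-C\sqrt{K\log L}}\alpha_1^K\qquad\text{and}\qquad I_{A_K}(n)\le\beta_1^K\quad(n\notin\mS_\gamma),$$
where $c$, $C$, and $L$ are independent of $K$.

Pick $\alpha_2\in(0,\alpha_1)$ and $\eta>0$ with $\beta_1\le\alpha_2^{\kappa+2\eta}$. Given a small $\alpha$, choose $K$ with $\alpha_2^{K+1}<\alpha\le\alpha_2^K$. If $\alpha$ is small enough, then $\mu(A_K)\ge\alpha_2^K\ge\alpha$ and
$$\beta_1^K\le(\alpha/\alpha_2)^{\kappa+2\eta}\le\alpha^{\kappa+\eta}.$$
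Take for $A$ a subset of $A_K$ of measure $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{collinear}]
By Theorem \ref{matrix} and the definitions,
$$\epddB=\pddB\le\pdd^+\le\epdd.$$
If the smallest of these functions is somewhere below $\alpha^\kappa$, then so is the largest, by Proposition \ref{amplify}.
\end{proof}

\subsection{Removing the exceptional differences}

The sets from Section \ref{easy} may still have $o(N)$ popular differences when $r=1$. A second round of sampling gets rid of all the nonzero ones.

\begin{prop}\label{cleaning}
Let $P$ be as in Theorem \ref{main}. There is $C=C(P)$ such that, if $\pdd^+_P(\alpha)<\beta\le\frac12$, then
$$\pdd_P\big(e^{-C\sqrt{\log(1/\beta)}}\,\alpha\big)\le3\beta.$$
\end{prop}

\begin{proof}
All constants depend only on $P$. Write $P=QP'$, where $Q\in\N$ and the coordinates of the points $v_0=0,v_1,\dots,v_k$ of $P'$ have no common factor. Then $\pdd_P\le\pdd_{P'}$, so it suffices to bound the latter. There are integer linear forms $\ell_i$ with $\sum_i\ell_i(v_i)=1$. Over $\Z$ or $\F_p$, a tuple $(x_0,\dots,x_k)$ has the form $(x+nv_i)_i$ if and only if
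\begin{equation}\label{equations}
x_i-x_0=\Big(\sum_j\ell_j(x_j-x_0)\Big)v_i\qquad(0\le i\le k),
\end{equation}
and then $n$ is the sum in parentheses. For the rest of the proof, $F$ and $I$ refer to $P'$.

\emph{Step 1: a set in $\F_p^d$.}
For arbitrarily large $N$, there is a subset of $[N]^d$ of density at least $\alpha$ that contains at most $\beta N^d$ translates of $nP$ for all but $o(N)$ values of $n$. Restrict it to its most populated residue class modulo $Q$ and rescale. This gives $E\subseteq[N]^d$ with $|E|\ge Q^{-d}\alpha N^d$ and the same property for $P'$. Choose a prime $p$ between $C_1N$ and $2C_1N$. If $C_1$ is large, every solution of \eqref{equations} modulo $p$ in $[N]^d$ is a solution over $\Z$, with $|n|<p/2$. So, as a subset of $\F_p^d$, the set $E$ has density at least $c_1\alpha$, and $I_E(g)\le\beta$ for all but $o(p)$ elements $g\in\F_p$.

\emph{Step 2: independent samples.}
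Let $D'=2d+1$ and $J=\lceil1/\beta\rceil$. Let $H$ be large, and take $p$ large in terms of $H$. For $j\in[J]$, choose $x_j\in\F_p^d$ and $q_j\in\F_p^{D'}$ uniformly and independently, and put
$$E_j=\{w\in[H]^{d\times D'}:x_j+wq_j\in E\}.$$
Call a nonzero integer row vector $\nu\in[-H,H]^{D'}$ \emph{bad for $j$} if
$$\E_{w\in[H]^{d\times D'}}F_E(\nu q_j,x_j+wq_j)>2\beta.$$
If the rows of $\nu$ and $w-w'$ are independent over $\Q$, they are independent modulo $p$, and then $(\nu q_j,x_j+wq_j,x_j+w'q_j)$ is uniform in $\F_p^{1+2d}$. By Lemma \ref{rank}, the average above differs from $I_E(\nu q_j)$ by a quantity with second moment at most $dH^{-d-1}$. Also $I_E(\nu q_j)>\beta$ with probability tending to $0$ as $p\to\infty$. So $\nu$ is bad for $j$ with probability at most $2d\beta^{-2}H^{-d-1}$. The probability that some $\nu$ is bad for two different indices is at most
$$(3H)^{2d+1}J^2\left(2d\beta^{-2}H^{-d-1}\right)^2,$$
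which tends to $0$ as $H\to\infty$. The density of $E_j$ also has variance at most $dH^{-d-1}$. We can therefore fix a choice in which each $\nu$ is bad for at most one $j$, and $|E_j|\ge\frac12c_1\alpha H^{dD'}$ for all $j$.

\emph{Step 3: assembling the samples.}
Let $u:\Z^d\to\Z$ be a surjective homomorphism that is injective on $P'$. Take $\wp$ and $S=\{y_1,\dots,y_J\}$ from Lemma \ref{behrend} for $a_i=u(v_i)$. Using a basis of $\ker u$ and a vector in $u^{-1}(1)$, choose sets $Y_j\subseteq u^{-1}(y_j)$ of size $\wp^{d-1}$ inside $[-C_2\wp,C_2\wp]^d$. For a large constant $\lambda\in\N$, put
$$\widetilde E=\Big\{z+\lambda\wp\sum_{l=1}^{D'}(\lambda H)^{l-1}w_l\ :\ j\in[J],\ z\in Y_j,\ w\in E_j\Big\},$$
where $w_l$ is the $l$-th column of $w$. If $\lambda$ is large, then $\widetilde E\subseteq[\widetilde N]^d$ with $\widetilde N=\lambda\wp(\lambda H)^{D'}$, the digits $z,w_1,\dots,w_{D'}$ of a point are unique, and every solution of \eqref{equations} in $\widetilde E$ is a solution digit by digit. In particular, $\widetilde E$ has density at least $c_2\alpha J/\wp$.

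Consider a translate of $nP'$ in $\widetilde E$ with $n\ne0$. Its digits have the form $(z+n_0v_i,\,w+v_i\nu)$, with $|\nu|<H$. As $u(z)+a_in_0\in S\subseteq[\wp]$ for all $i$, we have $\wp\mid n_0$ and $|n_0|<\wp$, so $n_0=0$. Hence all points of the translate come from the same $j$, and $\nu$ is a nonzero vector determined by $n$. The number of such translates is therefore at most
$$\wp^{d-1}H^{dD'}(2\beta J+1)\le3\beta J\wp^{d-1}H^{dD'}\le3\beta\widetilde N^d.$$
Since $\widetilde N\to\infty$ with $H$, we get $\pdd_{P'}(c_2\alpha J/\wp)\le3\beta$. The bound on $\wp$ in Lemma \ref{behrend} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Statements (i) and (iii) say, respectively, that $\epdd_P(\alpha)\ge\alpha^\kappa$ and $\pdd_P(\alpha)\ge\alpha^\kappa$ for all $\alpha\in(0,1)$. If $\pddB_P(\alpha)\ge\alpha^\kappa$ for all $\alpha$, then (iii) holds by definition, (i) holds by Proposition \ref{upper}, and (ii) follows from (i).

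Otherwise, Proposition \ref{amplify} shows that (i) and (ii) fail and that
$$\pdd_P^+(\alpha)\le\epdd_P(\alpha)\le\alpha^{\kappa+\eta}$$
for small $\alpha$. Apply Proposition \ref{cleaning} with $\beta=2\alpha^{\kappa+\eta}$. Since $\pdd_P$ is nondecreasing, for each $\eta'>0$ we get $\pdd_P(\alpha^{1+\eta'})\le6\alpha^{\kappa+\eta}$ for all small $\alpha$. Taking $\eta'<\eta/\kappa$ shows that $\pdd_P(\alpha)<\alpha^\kappa$ for all small $\alpha$. So (iii) fails too.

Thus, for $\kappa>\kappa(P)$ both $\epdd_P$ and $\pdd_P$ are at least $\alpha^\kappa$, while for $0<\kappa<\kappa(P)$ both are less than $\alpha^\kappa$ for all small $\alpha$. This gives the two limits.
\end{proof}

\section{Finite modules and 3-point configurations}\label{sec:modules}

\subsection{Proof of Theorem \ref{modules}}

We view elements of $(R^\infty)^d$ and $(R^\infty)^r$ as matrices with columns indexed by $\N$, almost all of them zero. Let $\mathcal T$ be the set of $\nu\in(R^\infty)^r$ that have all $r$ standard basis vectors among their columns. It contains a translate of every finite set, so its complement is not syndetic. Enumerate $\mathcal T$, and fix constants $C_\nu>0$ with $\sum_{\nu\in\mathcal T}C_\nu^{-1}<\frac12$. For each $\nu\in\mathcal T$, choose $w_{\nu,1},w_{\nu,2},\ldots\in(R^\infty)^d$, each consisting of a single $d\times d$ identity block, whose sets of nonzero columns are disjoint from each other and from that of $\nu$.

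Let $\beta>\pdd^+_{\M,R}(\alpha)$. For each $N\ge2$ there are a finite module $G_N$ and a set $E_N\subseteq G_N^d$ of density at least $\alpha$ such that $I_{E_N}(g)>\beta$ for a proportion at most $N^{-2}$ of all $g$. Let $q\in G_N^\N$ have independent uniform coordinates. For $\nu\in\mathcal T$, the elements $\nu q,w_{\nu,1}q,w_{\nu,2}q,\dots$ are independent and uniform. So the left side of
\begin{equation}\label{modulevariance}
\E_{x\in G_N^d}\left|\E_{l\in[4^j]}F_{E_N}(\nu q,x+w_{\nu,l}q)-I_{E_N}(\nu q)\right|^2\le C_\nu2^{-j}
\end{equation}
has expectation at most $4^{-j}$. By Markov's inequality, we can fix $q$ such that \eqref{modulevariance} holds for all $\nu\in\mathcal T$ and $j\ge1$, and $I_{E_N}(\nu q)\le\beta$ for the first $N$ elements of $\mathcal T$.

Let $\mu_N$ be the law of $(\ind_{E_N}(x+wq))_{w\in(R^\infty)^d}$ for uniform $x$, and let $\mu$ be a weak limit point. It is shift-invariant, and $A=\{\omega:\omega_0=1\}$ has $\mu(A)\ge\alpha$. With $F_\nu=\prod_iT_{M_i\nu}\ind_A$, we have
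$$\int\left(\E_{l\in[4^j]}T_{w_{\nu,l}}F_\nu-\beta\right)_+^2d\mu\le C_\nu2^{-j}$$
for all $\nu\in\mathcal T$ and all $j$. Conditioning on the invariant $\sigma$-algebra $\mI$ and using Jensen's inequality, we get $\E(F_\nu\mid\mI)\le\beta$. Hence some ergodic component gives $A$ measure at least $\alpha$ and has $I_A\le\beta$ on $\mathcal T$. This proves $\epdd_{\M,R}(\alpha)\le\beta$.

If $R$ is finite, the subgroups $(R^N)^d$ and $(R^N)^r$ form F{\o}lner sequences. The reverse inequality then follows from Lemmas \ref{orbit} and \ref{negligible}, as in Proposition \ref{upper}. \qed

\subsection{Proof of Corollary \ref{threepoint}}

(1) Let $\M=(0,M_1,M_2)$, and consider the pattern
$$\widetilde\M=\left(0,\begin{pmatrix}M_1&0\\0&1\end{pmatrix},\begin{pmatrix}M_2&0\\0&2\end{pmatrix}\right)$$
in $\Z^{d+1}$. The difference of its last two matrices is nonsingular, so $\epdd_{\widetilde\M}(\alpha)\ge\alpha^3$ for all $\alpha$ by Theorem \ref{ack}. The last coordinate is a collinear quotient, so $\epddB_{\widetilde\M}(\alpha)\ge\alpha^3$ by Theorem \ref{collinear}. An ergodic $\Z^d$-system becomes an ergodic $\Z^{d+1}$-system if the last generator acts trivially. The projection $\Z^{d+1}\to\Z^d$ maps syndetic sets to syndetic sets and $B(\theta,\rho)$ to $B(\theta,\rho)$. Hence $\epddB_\M(\alpha)\ge\alpha^3$, and Theorem \ref{matrix} gives
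$$\pdd^+_\M(\alpha)\ge\pddB_\M(\alpha)\ge\alpha^3.$$

(2) Let $R=\Z[t]$ and $\M=(0,t,t+1)$. Theorem \ref{ack}, applied to the group $R^\infty$, gives $\epdd_{\M,R}(\alpha)\ge\alpha^3$. So $\pdd^+_{\M,R}(\alpha)\ge\alpha^3$ by Theorem \ref{modules}. Make $G$ an $R$-module by letting $t$ act as $\varphi\circ(\psi-\varphi)^{-1}$. For $h=(\psi-\varphi)(g)$ we have $th=\varphi(g)$ and $(t+1)h=\psi(g)$, and the claim follows. \qed

\begin{rem}
In the same way, taking $R=\Z[1/6]$ and using \cite[Theorem 1.11]{ABB} or \cite[Theorem 1.3]{Shalom}, one obtains a positive proportion of differences with $(\alpha^4-\eps)|G|$ four-term progressions in every finite abelian group $G$ of order coprime to $6$.
\end{rem}

\section{Limits of the correspondence}\label{sec:limits}

\subsection{Proof of Theorem \ref{geometric}}

The box $\Pi_n$ splits into many cells that are almost invariant under every relevant difference. We place an independently randomized Behrend set in each cell, imitating the non-ergodic example of \cite[Theorem 2.1]{BHK}. Related randomizations appear in \cite{FPZ}.

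Take $\wp$ and $S$ from Lemma \ref{behrend} for the integers $0,k,k+1$ and a large $J$, and put
$$B=\bigcup_{y\in S}\Big[\frac y\wp,\frac y\wp+\frac1{(2k+2)\wp}\Big)\subseteq\T.$$
Write $m(B)=2\delta$, so that $\delta\le\frac18$ and $\delta=J^{-o(1)}$. Suppose that $s$, $s+kt$, $s+(k+1)t$ lie in the intervals indexed by $y_0,y_1,y_2$. Then $y_0+ky_2\equiv(k+1)y_1$ modulo $\wp$. Lemma \ref{behrend} with $h=y_2-y_1$ gives $y_1=y_2$, and so $\|t\|<1/(2\wp)$. Hence, for large $J$,
\begin{equation}\label{circle}
\iint\ind_B(s)\ind_B(s+kt)\ind_B(s+(k+1)t)\,ds\,dt\le\frac1J\le\frac{\delta^l}3.
\end{equation}

Identify $\Pi_n$ with $\{0,\dots,n\}^n$, written additively and equipped with the uniform probability measure. Constants may now depend on $k,l,\delta$. If $x,x+ky,x+(k+1)y\in\Pi_n$, then $y$ is a difference of two points of $\Pi_n$, so $y\in\{-n,\dots,n\}^n$. The proportion of such $x$ is at most
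$$\prod_i\Big(1-\frac{|y_i|}{n+1}\Big)\le\exp\Big(-\frac1{n+1}\sum_i|y_i|\Big).$$
This is at most $\delta^l$ unless $\sum_i|y_i|\le Cn$. Call the nonzero $y$ satisfying the last inequality \emph{short}.

Take eight disjoint blocks of $\lfloor n/8\rfloor$ coordinates, and let $\Sigma_1(x),\dots,\Sigma_8(x)$ be the sums over the blocks. They are independent and identically distributed, with standard deviation of order $n^{3/2}$. Divide $\R$ into intervals of length $n^{5/4}$. By averaging over the position of this grid, we can arrange that $\Sigma_1$ is within $(k+1)Cn$ of an endpoint with probability $O(n^{-1/4})$. By the Berry--Esseen theorem, $\Sigma_1$ lies in any one interval with probability $O(n^{-1/4})$. Partition $\Pi_n$ into cells according to the intervals containing $\Sigma_1,\dots,\Sigma_8$. Each cell has measure $O(n^{-2})$. Outside a set of $x$ of measure $O(n^{-1/4})$, every configuration $\{x,x+ky,x+(k+1)y\}\subseteq\Pi_n$ with short $y$ lies in the cell $Q(x)$ of $x$.

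For each cell $Q$, choose an affine map $\lambda_Q:\Z^n\to\T$ uniformly and independently, and let
$$E=\{x\in\Pi_n:\lambda_{Q(x)}(x)\in B\}.$$
For short $y$, the density of configurations in $E$ with difference $y$ is at most
$$O(n^{-1/4})+\E_{x\in\Pi_n}\prod_{a\in\{0,k,k+1\}}\ind_B\left(\lambda_{Q(x)}(x+ay)\right).$$
As $y\ne0$, the pair $(\lambda_Q(x),\lambda_Q(x+y)-\lambda_Q(x))$ is uniform in $\T^2$. So the last average has expectation at most $\delta^l/3$, by \eqref{circle}. It is a sum of independent contributions from the cells, each lying between $0$ and the measure of its cell. By Hoeffding's inequality, it exceeds $2\delta^l/3$ with probability at most $e^{-cn^2}$. Likewise, $E$ has density less than $\delta$ with probability at most $e^{-cn^2}$. There are at most $(2n+1)^n$ short vectors, so for large $n$ some choice avoids all these events. \qed

\subsection{Two examples and two questions}

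The first example explains why $\pdd^+$ is used for matrix patterns.

\begin{example}\label{special}
Let $d=r=3$, $M_1n=(n_1,n_2,0)$, and $M_2n=(2n_1,n_3,0)$. Letting the second generator act trivially, we see that $\epdd_\M$ is at most the corresponding density for three collinear points in $\Z^2$. This decays faster than any power of $\alpha$ by \cite[Theorem 7.2]{ABS}. On the other hand, average over $n=(0,h_1-h_0,h_2-h_0)$ with $h_0,h_1,h_2\in[H]$, where $H\to\infty$ and $H=o(N)$. H\"older's inequality shows that every $E\subseteq[N]^3$ of density $\alpha$ has $I_E(n)\ge\alpha^3-o(1)$ for some $n$ for which the three points are distinct.
\end{example}

The second shows that linearity of the pattern is essential.

\begin{example}
The family $\{n,2n,n^3\}$ satisfies the ergodic bound $\mu(A)^4-\eps$ on a syndetic set, by \cite[Theorem C]{Fra}. Let $B$ be as in \eqref{circle} with $k=1$ and $l=5$, let $N$ be prime, and let $E=\{x\in[N]:x^2/N\in B\}$. A configuration $\{x,x+n,x+2n,x+n^3\}$ fits in $[N]$ only if $|n|\le N^{1/3}$. For such $n\ne0$, we have $n^2/N=o(1)$, while $(x^2/N,2nx/N)$ is asymptotically equidistributed in $\T^2$, uniformly in $n$, by the bound for Gauss sums. So $E$ has density $2\delta+o(1)$ and contains at most $\delta^5N$ configurations with any given nonzero difference.
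\end{example}

Our arguments leave the following two points open.

\begin{quest}
Is $\pdd_P(\alpha)=\epdd_P(\alpha)$ for every finite $P\subseteq\Z^d$ and every $\alpha$? By Theorem \ref{main}, the two functions have the same exponent at $0$.
\end{quest}

\begin{quest}
Does Theorem \ref{collinear} hold for patterns without a collinear quotient? The hypothesis enters its proof only through Lemma \ref{merge}.
\end{quest}

\end{document}
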